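# Quasi-isometric rigidity of surface braid groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g,n\ge2$. Kida and Yamagata proved that every isomorphism between finite index subgroups of the $n$-strand braid group of a closed orientable surface of genus $g$ is induced by a mapping class. We prove the same for every quasi-isometry. We also show that the quasi-isometry type determines $g$ and $n$, and we determine all finitely generated groups quasi-isometric to these braid groups.

## 1. Introduction

Let $\Sigma_g$ be a closed orientable surface of genus $g\ge2$, and let $S_{g,n}$ be the complement of $n\ge2$ marked points. The pure braid group $P_{g,n}$ is the kernel of $\mathrm{PMod}(S_{g,n})\to\mathrm{Mod}(\Sigma_g)$. It has finite index in the braid group $B_n(\Sigma_g)$ and is normal in the extended mapping class group $\mathrm{Mod}^\pm(S_{g,n})$. We give it its own word metric $d$.

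**Previous results.** Kida and Yamagata [KY1] proved that every isomorphism between finite index subgroups of $P_{g,n}$ is conjugation by an element of $\mathrm{Mod}^\pm(S_{g,n})$. They extended this to injective homomorphisms from finite index subgroups into $P_{g,n}$ [KY2]. McLeay [Mc] computed the commensurators of many other normal subgroups. Chifan and Kida [CK] proved measure equivalence rigidity for surface braid groups.

Much less was known about quasi-isometries. Mapping class groups are quasi-isometrically rigid [BKMM, H1], but this does not pass to $P_{g,n}$, which has infinite index and is exponentially distorted [BFP]. Cohomological dimension determines $n$. For the genus, the best result I know is due to Hagen and Sisto [HS]: for $n\ge5$, the group $B_n(\Sigma_2)$ is not quasi-isometric to $B_n(\Sigma_n)$. They pose the problem of distinguishing quasi-isometry classes of surface braid groups.

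**New results.**

**Theorem A.** *Let $g,g',n,n'\ge2$.*

1. *If $P_{g,n}$ and $P_{g',n'}$ are quasi-isometric, then $(g,n)=(g',n')$.*
2. *Every quasi-isometry $F$ of $P_{g,n}$ is at finite distance from $x\mapsto\varphi x\varphi^{-1}$ for a unique $\varphi\in\mathrm{Mod}^\pm(S_{g,n})$. Thus*
$$\mathrm{QI}(B_n(\Sigma_g))\cong\mathrm{Mod}^\pm(S_{g,n}).$$
3. *For each $K$ there are a constant $K'$ and a finite set $\Omega\subset\mathrm{Mod}^\pm(S_{g,n})$ with the following property. If $F$ in (2) is a $K$-quasi-isometry, then for some $\eta\in\Omega$ we have $\varphi\in P_{g,n}\eta$ and $d(F(x),\varphi x\eta^{-1})\le K'$ for all $x$.*

**Corollary B.** *A finitely generated group is quasi-isometric to $B_n(\Sigma_g)$ if and only if it admits a homomorphism with finite kernel onto a subgroup of $\mathrm{Mod}^\pm(S_{g,n})$ commensurable with $P_{g,n}$.*

The commensurator theorem [KY1, Theorem 1.1(i)] follows from Theorem A and is not used in its proof. We make no claim about the subgroup $P_s(S)$ also treated in [KY1]. Part (2) fails for $n=1$, when the group is a surface group, and for $g=1$, when the pure braid group has a direct factor $\mathbb Z^2$.

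**Method.** We show that every quasi-isometrically embedded copy of $\mathbb H^2\times\mathbb R^{n-1}$ lies near a coset of the stabilizer of a disc containing all the marked points (§§4–5). Quasi-isometries therefore permute such discs. For each disc we obtain a circle homeomorphism preserving the lifts of simple closed geodesics. Such homeomorphisms come from mapping classes (§6), which we then assemble (§7).

I take the use of supports of top-dimensional cycles from Whyte and Mosher [Mo], and the use of separating sets in asymptotic cones from [KL, BM]. Section 6 is in the spirit of Schwartz's pattern rigidity [Sw] and uses the idea behind Thurston's chain recurrence. Lemma 3.3 is an instance of Putman's connectivity trick [Pu]. The final reduction to a graph of curves follows Ivanov's strategy.

## 2. Notation and quoted results

Write $\Sigma,S,P$ for $\Sigma_g,S_{g,n},P_{g,n}$. Let $*_1,\dots,*_n$ be the marked points, and put $k=n-1$. A *$K$-quasi-isometry* or *$K$-quasi-isometric embedding* has all its constants at most $K$. *Uniform* means depending only on $K$, the groups, and the choices fixed in this section. For standard surface topology see [FM].

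Let $\pi=\pi_1(\Sigma,*_1)$. We regard it as the point-pushing subgroup of $\mathrm{Mod}^\pm(\Sigma,*_1)=\mathrm{Aut}(\pi)$, that is, as the inner automorphisms. Forgetting $*_2,\dots,*_n$ gives a surjection $p:P\to\pi$. Its kernel $N$ is an iterated extension of $k$ finitely generated free groups. Hence $P$ has a finite classifying space of dimension $n+1$, and it is a duality group of dimension $n+1$ [BE]. Fix a hyperbolic metric on $\Sigma$ and identify $\pi$ coarsely with $\mathbb H^2$.

A *full disc* is a disc in $\Sigma$ containing all marked points in its interior. Let $\mathcal D$ be the set of isotopy classes in $S$ of boundaries of full discs, and let $D_c$ be the disc bounded by $c$. Distinct elements of $\mathcal D$ intersect, and $P$ acts transitively on $\mathcal D$. Fix $c_0\in\mathcal D$ and put
$$H=\mathrm{Stab}_P(c_0),\qquad H_c=\{x\in P:xc_0=c\}.$$
The sets $H_c$ are the left cosets of $H$.

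Let $B\le H$ be the Artin pure braid group of $D_{c_0}$, and let $T$ be the Dehn twist about $c_0$. Then $B=\langle T\rangle\times B^0$ with $B^0\cong\mathrm{PMod}(S_{0,n+1})$. Write $\bar b$ for the $B^0$-coordinate of $b$. Fix an undistorted subgroup $\mathbb Z^k\le B$ generated by Dehn twists [FLM].

Fix a complete marking $\mu$ of $S$ whose base contains $c_0$ and a nonseparating curve $a_0$. A *domain* is an essential connected subsurface other than a pair of pants; annuli are allowed. A curve *cuts* a domain if its subsurface projection is nonempty. Write $d_V(x,y)$ for the projection distance $d_V(x\mu,y\mu)$, and write $d_c$ when $V$ is the annulus about $c$. We count that annulus as lying in $D_c$.

We use the following results, in which $\kappa$ is a fixed constant.

**(F1)** [MM2] Disjoint curves cutting $V$ have $d_V\le\kappa$. A base curve of $x\mu$ that cuts $V$ projects within $\kappa$ of $x\mu$. Also $d_V(x,y)\le\kappa d(x,y)+\kappa$. For each $\theta$, only finitely many mapping classes $x$ satisfy $d_V(1,x)\le\theta$ for all $V$.

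**(F2)** (Marking projections and product regions; [MM2], [BM, §§1–2].) The group $B$ is undistorted in $\mathrm{Mod}(S)$, hence in $P$. There is a coarsely Lipschitz retraction $\rho:P\to B$ with $d_V(x,\rho(x))\le\kappa$ for every $V$ lying in $D_{c_0}$. For every other $V$ and every $b\in B$, we have $d_V(1,b)\le\kappa$. For $b,b'\in B$,
$$d(b,b')\le\kappa\big(d_{c_0}(b,b')+d_{B^0}(\bar b,\bar b')+1\big).\tag{2.1}$$

**(F3)** [BM, Dimension Theorem] Compact subsets of asymptotic cones of $B^0$ have topological dimension at most $k-1$. Hence compact subsets of asymptotic cones of $B$ have dimension at most $k$.

**(F4)** ([H2], [V, Corollaries 1.2 and 1.5].) The graph $Y$ of nonseparating curves of $S$, with edges given by disjointness, is connected and hyperbolic. Its *witnesses*, the domains cut by every vertex, are the domains whose complement is a possibly empty union of discs in $\Sigma$. By the distance formula, for each $\theta$ there is $L$ such that $d_Y(a,a')\ge L$ implies $d_W(a,a')>\theta$ for some witness $W$.

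**(F5)** [Sc] Every automorphism of the graph of nonseparating curves of $S$, with edges given by intersection number one, is induced by an element of $\mathrm{Mod}^\pm(S)$.

**(F6)** [HW, Theorems VI.1 and VI.4] Let $E$ be a compact metrizable space of dimension at most $k$. Every continuous map $E\to\mathbb R^{k+1}$ can be uniformly approximated by maps omitting a given value. Every continuous map from a closed subset of $E$ to the sphere $\mathbb S^k$ extends to $E$.

**(F7)** [MSW, Lemma 2.2] For $c,c'\in\mathcal D$ and all sufficiently large $r$, the intersection of the $r$-neighbourhoods of $H_c$ and $H_{c'}$ is at finite Hausdorff distance from
$$J(c,c')=\mathrm{Stab}_P(c)\cap\mathrm{Stab}_P(c').$$

Let $\Phi:P\to Y$ be the Lipschitz map $\Phi(x)=xa_0$.

**Lemma 2.1.** *The map $p:H\to\pi$ is onto, with kernel $B$. Each $H_c$, with the metric of $P$, is uniformly quasi-isometric to $\pi\times B$ by a map whose first coordinate is $p$.*

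*Proof.* Let $U$ be the disc-pushing group, consisting of the elements of $P$ supported outside $D_{c_0}$. It is a central extension of $\pi$ by $\langle T\rangle$, and $H=UB=U\times B^0$. This gives the first assertion.

The Euler class of $U$ is bounded. By [G1], there is a set-theoretic section $s:\pi\to U$ such that $(\gamma,b)\mapsto s(\gamma)b$ is a quasi-isometry from $\pi\times B$ to $H$ with its own word metric. The $P$-length of $s(\gamma)b$ linearly bounds the length of $\gamma$, hence that of $s(\gamma)$, and hence, by (F2), the $B$-length of $b$. So $H$ is undistorted. Finally, $H_c=xH$ for some $x$ with $p(x)=1$. ∎

## 3. Discs and annuli

A *full annulus* is an essential annulus in $\Sigma$ containing all marked points in its interior, taken up to isotopy in $S$. Write $c\subset A$ if $D_c$ can be isotoped into $A$. In that case $A$ contains another element of $\mathcal D$: twist $c$ about a core curve of $A$ separating $*_1$ from $*_2$.

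Let $\mathcal L$ be the set of lifts to $\mathbb H^2$ of simple closed geodesics of $\Sigma$. Let $\ell_A\in\mathcal L$ be the axis of $\pi_1(A,*_1)\le\pi$. Then $\ell_{xA}=p(x)\ell_A$ for $x\in P$.

**Lemma 3.1.** *For fixed $c$, the map $A\mapsto\ell_A$ is a bijection from the full annuli containing $c$ to $\mathcal L$.*

*Proof.* Every simple closed geodesic is homotopic to the core of such an annulus, and $\mathrm{Stab}_P(c)$ surjects onto $\pi$. So the map is onto. If $\ell_A=\ell_{A'}$, then suitably oriented cores through $*_1$ are homotopic as based loops. They are therefore isotopic relative to $*_1$ [E]. So $\partial A$ and $\partial A'$ are isotopic in $\Sigma-\{*_1\}$, and hence in $\Sigma-D_c$. ∎

**Lemma 3.2.** *Let $c\ne c'$ in $\mathcal D$. If a full annulus $A$ contains both, then $p(J(c,c'))=\pi_1(A,*_1)$. If there is no such annulus, then $p(J(c,c'))$ is trivial.*

*Proof.* Use geodesic representatives for a hyperbolic metric on $S$. Let $R\subset\Sigma$ be a regular neighbourhood of $D_c\cup D_{c'}$ together with its complementary discs. Then $\pi_1(R)$ injects into $\pi$. The surface $R$ is not a disc, since otherwise both curves would be isotopic to $\partial R$. If $c,c'\subset A$, then $R\subset A$, so $R$ is a full annulus isotopic to $A$. If there is no such $A$, then $\pi_1(R)$ is nonabelian.

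Let $x\in J(c,c')$. Some power of $x$ has a representative that fixes $c\cup c'$ pointwise and preserves each complementary region. The regions inside $D_c\cup D_{c'}$ are discs, so this power acts trivially on $\pi_1(R,*_1)$. Nontrivial elements of $\pi$ have maximal cyclic centralizers, so $p(x)$ itself centralizes $\pi_1(R,*_1)$. This proves the second assertion and one inclusion in the first. For the other inclusion, the bounding pair map about $\partial A$ lies in $J(c,c')$ and maps to a generator of $\pi_1(A,*_1)$. ∎

A *chain* is a finite sequence in $\mathcal D$, together with a full annulus containing each consecutive pair.

**Lemma 3.3.**

1. *If $c,c'\in\mathcal D$ are disjoint from a nonseparating curve $a$, they are joined by a chain whose annuli lie in $\Sigma-a$.*
2. *Let $E$ be a finite set of nontrivial elements of $\mathrm{Mod}^\pm(\Sigma)$. Any $c,c'\in\mathcal D$ are joined by a chain such that no element of $E$ fixes the oriented core of any of its annuli.*

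*Proof.* Let $Q$ be $\Sigma-a$ or $\Sigma$. Attach disjoint bands to $D_c$ so that their cores give a standard generating set of $\pi_1(Q)$. Thickening the union of $D_c$ and the $i$-th band gives a full annulus $A_i\subset Q$.

The pure braid groups of the $A_i$ generate the pure braid group of $Q$. This follows by induction from the Fadell–Neuwirth sequence, because loops in the $A_i$ generate $\pi_1(Q-\{*_1,\dots,*_{j-1}\},*_j)$ for each $j$. The pure braid group of $Q$ acts transitively on full discs in $Q$. So $c'=x_1\cdots x_mc$, where each $x_j$ is a pure braid in some $A_{i_j}$. The curves $x_1\cdots x_jc$ and the annuli $x_1\cdots x_{j-1}A_{i_j}$ form a chain in $Q$. This proves (1).

When $Q=\Sigma$, the cores of these annuli are isotopic in $\Sigma$ to the nonseparating cores $a_1,\dots,a_{2g}$ of the $A_i$. So chains with these cores connect all of $\mathcal D$. Applying a mapping class, the same holds for the cores $\psi(a_1),\dots,\psi(a_{2g})$, for any $\psi\in\mathrm{Mod}(\Sigma)$. It remains to choose $\psi$.

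By north–south dynamics and the density of pseudo-Anosov fixed points, any finite set of curves can be moved into any nonempty open subset of $\mathcal{PML}(\Sigma)$. Some finite set of curves is fixed pointwise only by central mapping classes. Hence a noncentral element of $\mathrm{Mod}^\pm(\Sigma)$ has a closed, nowhere dense fixed set in $\mathcal{PML}(\Sigma)$. Choose $\psi$ moving all the $a_i$ off the fixed sets of the noncentral elements of $E$. The only possible nontrivial central element is the hyperelliptic involution in genus two, and it reverses every nonseparating curve. ∎

## 4. Separating sets in asymptotic cones

The first lemma says that the action on $Y$ is acylindrical modulo braid groups of discs, for paths making definite progress.

**Lemma 4.1.** *For each $r$ there is $L$ such that for each $R$ there is $R'$ with the following property. Suppose $d(x,x^+)\le R$ and $d_Y(\Phi x,\Phi x^+)\ge L$. Then the $R'$-neighbourhood of a single left coset of $B$ contains every $y\in P$ for which there is $y^+$ satisfying*
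$$d(y,y^+)\le R,\qquad d_Y(\Phi x,\Phi y)\le r,\qquad d_Y(\Phi x^+,\Phi y^+)\le r.$$

*Proof.* Translate so that $x=1$. There are then finitely many possibilities for $x^+$, so constants may depend on $x^+$. By (F4), for suitable $L=L(r)$ there is a witness $W$ with
$$d_W(\Phi x,\Phi x^+)>(2r+2)\kappa.$$
Choose a full disc $D=wD_{c_0}$, with $w\in P$, containing the complement of $W$.

Given $y$ and $y^+$, choose geodesics $[\Phi x,\Phi y]$ and $[\Phi x^+,\Phi y^+]$ in $Y$. Let $V$ be a domain. If every vertex of one of these geodesics cuts $V$, then (F1) bounds $d_V(1,y)$ in terms of $r$ and $R$.

Otherwise, there are a vertex $a$ of the first geodesic and a vertex $a^+$ of the second that do not cut $V$. Since $d_W(a,a^+)>2\kappa$, no curve disjoint from both $a$ and $a^+$ cuts $W$. Every such curve therefore lies in $D$, and so $V$ lies in $D$.

Thus $d_V(1,w^{-1}y)$ is bounded for all $V$ not lying in $D_{c_0}$. By (F2), $d_V(\rho(w^{-1}y),w^{-1}y)$ is bounded for all $V$. By (F1), the element $\rho(w^{-1}y)^{-1}w^{-1}y$ belongs to a fixed finite subset of $P$. Hence $y$ is boundedly close to $wB$ in the metric of $P$. ∎

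**Lemma 4.2.** *Given $m,\Lambda\ge1$, there is $r$ such that for each integer $L\ge1$ there are $R,\ell_0$ with the following property. Let $\gamma$ be a geodesic in $Y$ of length $\ell\ge\ell_0$. Let $\alpha_1,\dots,\alpha_m$ be discrete paths in $Y$, each with at most $\Lambda\ell$ steps of size at most $\Lambda$. Suppose each starts and ends within $\ell/10$ of the respective endpoints of $\gamma$. Then there are $v,v^+\in\gamma$ at distance $L$, and times $s_i\le s_i^+\le s_i+R$, such that for all $i$,*
$$d_Y(\alpha_i(s_i),v)\le r,\qquad d_Y(\alpha_i(s_i^+),v^+)\le r.$$

*Proof.* Let $q:Y\to\gamma=[0,\ell]$ be a nearest point projection. By hyperbolicity, there is $\delta$ such that $|q(y)-q(y')|\le d_Y(y,y')+\delta$ always, and $|q(y)-q(y')|\le\delta$ whenever $d_Y(y,y')\le d_Y(y,\gamma)$. Fix an integer $\nu>\Lambda+2\delta$. We take $\ell$ large throughout.

Consider one path $\alpha$. For an integer $t\in[\ell/5,4\ell/5]$, let $s(t)$ be the first time at which $q\alpha\ge t$. Then $s$ is nondecreasing and $t\le q\alpha(s(t))\le t+\Lambda+\delta$. For positive integers $j\le\ell/10$, telescoping gives
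$$\sum_{\ell/5\le t\le7\ell/10}\big(s(t+j)-s(t)\big)\le j\Lambda\ell.\tag{4.1}$$

Put $r'=100m\nu\Lambda$ and $R=100mL\Lambda$. Call $t$ *far* if $d_Y(\alpha(s(t)),\gamma)>\Lambda r'$, and *slow* if $s(t+L)-s(t)>R$. If $t$ is far, then $q\alpha$ stays below $t+\nu$ until time $s(t)+r'$, so $s(t+\nu)-s(t)>r'$. By (4.1), at most $\ell/(100m)$ integers in $[\ell/5,7\ell/10]$ are far, and at most that many are slow.

Hence some $t\in[\ell/5,\ell/2]$ has the following property for all $m$ paths: $t$ is not slow, and neither $t$ nor $t+L$ is far. Take $v=\gamma(t)$, $v^+=\gamma(t+L)$ and $r=\Lambda r'+\Lambda+\delta$. ∎

Let $P_\omega$ be an asymptotic cone of $P$, with ultrafilter $\omega$, scales $\lambda_j\to\infty$ and arbitrary basepoints. The corresponding cone $Y_\omega$ is an $\mathbb R$-tree, and $\Phi$ induces a Lipschitz map $\Phi_\omega:P_\omega\to Y_\omega$.

A *branch at $u$* is a component of $Y_\omega-\{u\}$. A *sheet* is a nonempty subset of $P_\omega$ that is the ultralimit of a sequence of cosets $x_jB$. By (F2) and (F3), each sheet is a uniformly Lipschitz retract of $P_\omega$, and its compact subsets have dimension at most $k$.

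**Lemma 4.3.** *If $C$ is a branch, then every separable subset of the frontier of $\Phi_\omega^{-1}(C)$ lies in a sheet.*

*Proof.* Let $C$ be a branch at $u$. Let $z^1,z^2,\dots$ be dense in the given subset, with $z^i$ represented by $(z^i_j)_j$. Each $z^i$ maps to $u$.

Fix $m$ and $\varepsilon>0$. For $i\le m$, choose $w^i\in\Phi_\omega^{-1}(C)$ with $d(z^i,w^i)<\varepsilon$. The arcs $[u,\Phi_\omega w^i]$ share an initial segment $[u,v]$ with $v\ne u$. Moving $w^i$ along a geodesic towards $z^i$, we may assume that $\Phi_\omega w^i=v$.

Choose representing sequences $(w^i_j)$, $(u_j)$ and $(v_j)$, and join $z^i_j$ to $w^i_j$ by a geodesic in $P$. For $\omega$-almost every $j$, these geodesics have length less than $\varepsilon\lambda_j$. Their $\Phi$-images satisfy the hypotheses of Lemma 4.2 for $[u_j,v_j]$, with $\Lambda$ independent of $j$.

Take $r$ from Lemma 4.2. Choose $L$ so that $L-2r$ exceeds the threshold in Lemma 4.1 for the constant $2r$. The two lemmas give a coset of $B$ that comes within $R'$ of all $m$ geodesics, with $R'$ independent of $j$. So, for $\omega$-almost every $j$, one coset of $B$ comes within $2\varepsilon\lambda_j$ of each of $z^1_j,\dots,z^m_j$.

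Now let $m(j)$ be the largest $m\le j$ for which some coset $x_jB$ comes within $\lambda_j/m$ of each of $z^1_j,\dots,z^m_j$. We have shown that $m(j)\to\infty$ along $\omega$. The ultralimit of these cosets is closed and contains every $z^i$. ∎

**Lemma 4.4.** *For each $K$ there is $m_0$ such that, for every $K$-bi-Lipschitz embedding $e:\mathbb R^n\to P_\omega$, at most $m_0$ pairwise disjoint branches meet $\Phi_\omega e(\mathbb R^n)$.*

*Proof.* Let $C$ be a branch for which the open set $U=(\Phi_\omega e)^{-1}(C)$ is nonempty and proper. By Lemma 4.3, $e(\partial U)$ lies in a sheet. Let $\rho_\omega$ be the retraction onto this sheet. Extend $e^{-1}$ coordinatewise to a $\sqrt nK$-Lipschitz map $q:P_\omega\to\mathbb R^n$.

The map $\theta=q\rho_\omega e$ is $\Lambda$-Lipschitz for a uniform $\Lambda$, and it fixes $\partial U$ pointwise. Therefore
$$|\theta(y)-y|\le(\Lambda+1)\,d(y,\partial U).\tag{4.2}$$

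Fix $x\in U$ and $R>0$. We claim that some $y\in U$ with $|y-x|=R$ has $d(y,\partial U)\ge R/(\Lambda+1)$. Suppose not, and let $O=\{y\in U:|y-x|<R\}$. By (4.2), the straight-line homotopy from the identity to $\theta$ avoids $x$ on $\partial O$. So $\deg(\theta,O,x)=1$, and every map on $\overline O$ sufficiently close to $\theta$ takes the value $x$. But $\theta|_{\overline O}$ factors through the compact set $\rho_\omega e(\overline O)$, which has dimension at most $n-1$. This contradicts (F6).

Suppose $m\ge2$ pairwise disjoint branches meet the image. For large $R$, the claim gives $m$ disjoint open balls of radius $R/(\Lambda+1)$ inside the ball of radius $3R$ about the origin. Hence $m\le(3\Lambda+3)^n$. ∎

## 5. Copies of $\mathbb H^2\times\mathbb R^{n-1}$

Put $M=\mathbb H^2\times\mathbb R^k$. Its dimension equals the cohomological dimension of $P$. This allows us to lift paths from $\pi$ to any copy of $M$ in $P$.

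**Lemma 5.1.** *There are constants $r_\gamma$, for $\gamma\in\pi$, with the following property. Let $f:M\to P$ be a $K$-quasi-isometric embedding. There is a set $Z\subset P$, at uniform Hausdorff distance from $f(M)$, such that for all $x\in Z$ and $\gamma\in\pi$ some $x'\in Z$ satisfies*
$$p(x')=p(x)\gamma,\qquad d(x,x')\le r_\gamma.$$

*Proof.* Let $X$ be the universal cover of a finite simplicial classifying space for $P$ of dimension $n+1$. Put $\Delta=H_c^{n+1}(X;\mathbb Z)=H^{n+1}(P;\mathbb ZP)$. Each oriented $(n+1)$-simplex $\sigma$ has a dual class $[\sigma]\in\Delta$, and these classes span $\Delta$.

*The module $\Delta$ is finitely generated over $N$.* The top corner of the Lyndon–Hochschild–Serre spectral sequence, and Poincaré duality for $\pi$, give
$$\Delta\cong H^2(\pi;H^k(N;\mathbb ZP))\cong H_0(\pi;H^k(N;\mathbb ZP)).$$
The coefficient module is a direct sum of copies of $H^k(N;\mathbb ZN)$, which $\pi$ permutes simply transitively. Hence $\Delta\cong H^k(N;\mathbb ZN)$ as an $N$-module. This module is finitely generated, because $N$ has a finite classifying space of dimension $k$.

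Fix a finite set $E$ of oriented $(n+1)$-simplices that represents every $P$-orbit and whose classes generate $\Delta$ over $N$. Since $X$ is uniformly contractible, after a uniformly bounded change we may regard $f$ as a proper continuous map $M\to X$. Define
$$\zeta=f^*:\Delta\to H_c^{n+1}(M)=\mathbb Z,\qquad Z=\{x\in P:\zeta[x\sigma]\ne0\text{ for some }\sigma\in E\}.$$
If $\zeta[x\sigma]\ne0$, then $x\sigma$ meets $f(M)$. So $Z$ lies uniformly close to $f(M)$.

For the converse, let $X_0$ be the union of the closed simplices meeting $f(M)$. Choose a continuous uniform coarse inverse $\bar f:X_0\to M$. The geodesic homotopy shows that $\bar ff$ is properly homotopic to the identity. Given $z\in M$, pull back the generator of $H^{n+1}(M,M-\{z\})$ by $\bar f$. The result is represented by a simplicial cocycle on $X_0$ supported uniformly close to $f(z)$. Its extension by zero is a cocycle on $X$, because it has top dimension. The value of $\zeta$ on this cocycle is $\pm1$, so $\zeta$ is nonzero on some simplex of its support. Thus $Z$ comes uniformly close to $f(z)$.

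Finally, given $\gamma$, choose $s\in p^{-1}(\gamma)$. For each $\sigma\in E$, write $[s^{-1}\sigma]$ as a finite integer combination of classes $[w\sigma']$, with $w\in N$ and $\sigma'\in E$. If $\zeta[x\sigma]\ne0$, then $\zeta[xsw\sigma']\ne0$ for one of these finitely many pairs $(w,\sigma')$. Take $x'=xsw$. ∎

**Proposition 5.2.** *Let $f:M\to P$ be a $K$-quasi-isometric embedding.*

1. *The image of $f$ lies in a uniform neighbourhood of some $H_c$.*
2. *For each $t\in\mathbb R^k$, the map $z\mapsto pf(z,t)$ is a uniform quasi-isometry $\mathbb H^2\to\pi$.*

*Proof.* Take any sequence of $K$-quasi-isometric embeddings $f_j$, any basepoints in $M$, and any scales $\lambda_j\to\infty$. They give a bi-Lipschitz embedding
$$f_\omega:\mathbb T\times\mathbb R^k\to P_\omega,$$
where $\mathbb T$ is an $\mathbb R$-tree in which every point lies on a line. Put $\Psi=\Phi_\omega f_\omega$ and $V_z=\{z\}\times\mathbb R^k$.

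*Step 1. Each $x\in\mathbb T\times\mathbb R^k$ lies in the closure of $\Psi^{-1}(C)$ for at least three branches $C$ at $\Psi(x)$.*

By Kra's theorem [FM, Chapter 14], the normal subgroup $\pi\le\mathrm{Mod}(\Sigma,*_1)$ contains independent pseudo-Anosov elements $\gamma_1,\gamma_2$. Put $\gamma_3=\gamma_1^{-1}$. In the hyperbolic curve graph of $\Sigma-\{*_1\}$, their forward orbits are quasi-geodesic rays with distinct endpoints [MM1].

Apply Lemma 5.1 to $f_j$. Starting at any point $y\in Z$, we obtain uniformly Lipschitz paths $\alpha_i:\mathbb N\to Z$ with $p\alpha_i(s)=p(y)\gamma_i^s$. The forgetful map from $Y$ to the curve graph of $\Sigma-\{*_1\}$ is Lipschitz and equivariant. So there is a fixed $\varepsilon>0$ with
$$d_Y(\Phi\alpha_i(s),\Phi\alpha_{i'}(t))\ge\varepsilon(s+t)-1/\varepsilon\qquad(i\ne i').$$
In the limit we get three paths in the image of $f_\omega$, starting at $f_\omega(x)$. At positive times, their images in $Y_\omega$ avoid $\Psi(x)$ and are pairwise disjoint. They therefore lie in distinct branches at $\Psi(x)$.

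*Step 2. The map $\Psi$ is constant on each $V_z$.*

Let $m(z)$ be the largest number of pairwise disjoint branches meeting $\Psi(V_z)$. Since $V_z$ lies in an $n$-dimensional flat, Lemma 4.4 bounds $m(z)$. If $\Psi$ is nonconstant on some $V_z$, then the maximum $m$ of these numbers is at least two. Choose $z$ attaining it.

Choose $y_1,\dots,y_m\in\Psi(V_z)$ in pairwise disjoint branches. The complement of a branch is convex, so the $y_i$ are the leaves of the finite tree $\tau$ that they span. By connectedness, $\tau\subset\Psi(V_z)$.

Choose a point $u=\Psi(z,t)$ of valence two in $\tau$. Choose $u_i\in\tau-\{y_i\}$ very close to $y_i$, and let $C_i$ be the branch at $u_i$ containing $y_i$. By Step 1, there is a branch $C$ at $u$ that misses $\tau$ and whose preimage accumulates at $(z,t)$. The branches $C,C_1,\dots,C_m$ are pairwise disjoint.

Take $(z',t')$ close to $(z,t)$ with $\Psi(z',t')\in C$. By continuity, $\Psi(V_{z'})$ also meets each open set $C_i$. Thus $m(z')>m$, a contradiction.

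*Step 3. The image of $f_\omega$ lies in $\lim_\omega H_{c_j}$ for some sequence $\mathbf c=(c_j)$ in $\mathcal D$.*

By Steps 1 and 2, $f_\omega(V_z)$ lies in the frontier of the preimage of a branch. By Lemma 4.3, it lies in a sheet $\lim_\omega x_jB$. Put $\mathbf c(z)=(x_jc_0)_j$. We identify sequences that agree $\omega$-almost everywhere.

For any sequence $\mathbf c$ in $\mathcal D$, (F1) shows that
$$\delta_{\mathbf c}(x,y)=\lim_\omega d_{c_j}(x_j,y_j)/\lambda_j$$
is a continuous pseudometric on $P_\omega$. It has two properties.

- **(a)** If $\mathbf c'\ne\mathbf c$, then $\delta_{\mathbf c}$ vanishes on $\lim_\omega H_{c'_j}$. Indeed, every marking $x\mu$ with $x\in H_{c'_j}$ has the base curve $c'_j$, which crosses $c_j$.
- **(b)** If $O$ is a nonempty open subset of $V_z$, then $\delta_{\mathbf c(z)}$ does not vanish identically on $f_\omega(O)$. Otherwise, (2.1) would embed a $k$-ball in an asymptotic cone of $B^0$, contrary to (F3).

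By (b) and continuity, $\delta_{\mathbf c(z)}$ does not vanish identically on $f_\omega(V_{z'})$ for $z'$ near $z$. By (a), $\mathbf c(z')=\mathbf c(z)$. Since $\mathbb T$ is connected, $\mathbf c(z)$ is a constant $\mathbf c$, which proves Step 3. Properties (a) and (b) also show:

$(*)$ *If $\lim_\omega H_{c'_j}$ contains the $f_\omega$-image of a nonempty open set, then $\mathbf c'=\mathbf c$.*

*Step 4. Proof of (1).*

For $x\in M$ and $R\ge1$, choose $c(f,x,R)\in\mathcal D$ minimizing the integer
$$\max\{d(f(y),H_c):d(x,y)\le R\},$$
and call the minimum $e(f,x,R)$. We claim that there is a uniform $R$ such that $e(f,x,R)\le R$ and $c(f,x,R)=c(f,x',R)$ whenever $d(x,x')\le1$. This implies (1).

If the claim fails, choose counterexamples $f_j,x_j,x'_j$ with $R=j$. Form the cone with basepoints $x_j$ and scales $j$. By Step 3, both $e(f_j,x_j,j)/j$ and $e(f_j,x'_j,j)/j$ have ultralimit zero. Applying $(*)$ to the open unit ball gives
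$$c(f_j,x_j,j)=c_j=c(f_j,x'_j,j)$$
for $\omega$-almost every $j$. This is a contradiction.

*Step 5. Proof of (2).*

Return to an arbitrary cone. By Lemma 2.1, $\lim_\omega H_{c_j}$ is bi-Lipschitz to a product of cones $\pi_\omega\times B_\omega$. Since $p$ is constant on cosets of $B$, we can write
$$f_\omega(z,t)=(\alpha(z),\beta_z(t)).$$
Each $\beta_z$ is a bi-Lipschitz embedding. We show that all the $\beta_z$ have the same image.

Suppose $v\in\beta_z(\mathbb R^k)-\beta_{z'}(\mathbb R^k)$. Under $\beta:[z,z']\times\mathbb R^k\to B_\omega$, bounded sets have bounded preimages. So its image $E$ is a proper metric space. By (F3) and the countable sum theorem, the one-point compactification $E^+$ has dimension at most $k$.

Choose a small open $k$-ball about $v$ in $\beta_z(\mathbb R^k)$, with closure disjoint from $\beta_{z'}(\mathbb R^k)$. Collapsing its complement defines a map
$$\beta_z(\mathbb R^k)\cup\beta_{z'}(\mathbb R^k)\cup\{\infty\}\to\mathbb S^k.$$
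By (F6), this extends to $E^+$. Composing with $\beta$ gives a homotopy from a self-map of $\mathbb S^k$ of degree $\pm1$ to a constant map, which is impossible.

The images therefore agree. Since $f_\omega$ is injective, so is $\alpha$.

It follows that there is a uniform $j$ such that $d(z,z')\ge j$ implies $d(pf(z,t),pf(z',t))\ge d(z,z')/j$. Otherwise, counterexamples rescaled by $d(z_j,z'_j)$ would give a cone in which $\alpha$ is not injective. So $pf(\cdot,t)$ is a uniform quasi-isometric embedding. Its boundary map is a continuous injection between circles, hence is onto. By the Morse lemma, $pf(\cdot,t)$ is a uniform quasi-isometry. ∎

## 6. The pattern of simple geodesics

We identify a geodesic in $\mathbb H^2$ with its unordered pair of endpoints.

**Proposition 6.1.** *Let $\Sigma=\mathbb H^2/\pi$ and $\Sigma'=\mathbb H^2/\pi'$ be closed orientable surfaces. Let $\mathcal L,\mathcal L'$ be the sets of lifts of their simple closed geodesics. If a homeomorphism $h$ of $\partial\mathbb H^2$ satisfies $h(\mathcal L)=\mathcal L'$, then $h\pi h^{-1}=\pi'$.*

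*Proof.* Let $\overline{\mathcal L}$ be the closure of $\mathcal L$ in the space of geodesics. No member of $\overline{\mathcal L}$ crosses one of its $\pi$-translates.

Distinct lines $\ell,\ell'\in\mathcal L$ have no common endpoint. They have four *connectors*, the geodesics joining an endpoint of $\ell$ to an endpoint of $\ell'$. Write $\ell\sim\ell'$ if at least one connector lies in $\overline{\mathcal L}$ and at least one does not. The map $h$ preserves this relation. We first show that the equivalence classes it generates are the $\pi$-orbits.

*Twisting.* Let $\ell,\ell'$ be lifts of equal or disjoint curves $a,a'$. Suppose a lift $\tilde b$ of a simple closed geodesic crosses them consecutively among the lifts of $a\cup a'$. Apply large powers of the twists about $a$ and $a'$, lifted so as to fix the complementary region adjacent to both $\ell$ and $\ell'$.

On the boundary arc beyond $\ell$, the lifted map is a large translation along $\ell$ composed with the lift fixing the next region. That second lift preserves the compact subarc cut off by the next line that $\tilde b$ crosses. So the corresponding endpoint of $\tilde b$ converges to an endpoint of $\ell$, determined by the sign of the twist. The same holds at $\ell'$. Thus at least one connector lies in $\overline{\mathcal L}$. If $a\ne a'$, the signs are independent, and all four do.

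*If $\ell\sim\ell'$, they cover the same curve.* Suppose they cover $a\ne a'$ and have a connector $\xi\in\overline{\mathcal L}$. The closure of the $\pi$-orbit of $\xi$ has no crossings and contains $\ell$ and $\ell'$. Hence $a$ and $a'$ are disjoint, and $\xi$ projects to a simple geodesic in their complement that spirals onto both.

Truncate this geodesic at small collars and join its ends radially to $a$ and $a'$. This gives a simple arc $\alpha$, with interior disjoint from $a\cup a'$, that has a lift joining $\ell$ to $\ell'$. Extend $\{a,a'\}$ to a pants decomposition in which $\alpha$ joins two cuffs of one pair of pants. In each pair of pants take three disjoint arcs, one joining each pair of cuffs, with $\alpha$ among them. Glue these arcs across the cuffs. The resulting multicurve has no bigons with the pants curves. So its component containing $\alpha$ has a lift crossing $\ell$ and $\ell'$ consecutively. By twisting, all four connectors lie in $\overline{\mathcal L}$, and $\ell\not\sim\ell'$.

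*Lifts $\ell,\ell'$ of one curve $a$ that are crossed consecutively by a member of $\mathcal L$ satisfy $\ell\sim\ell'$.* Twisting gives one connector in $\overline{\mathcal L}$. We must exclude another.

Use the upper half-plane with $\ell=(0,\infty)$ and $\mathrm{Stab}_\pi(\ell)=\langle z\mapsto\lambda z\rangle$, where $\lambda>1$. Suppose $\xi_j\in\mathcal L$ converge to a connector $\xi$. For large $j$, the line $\xi_j$ crosses $\ell$. Otherwise its endpoints would have the same sign and ratio greater than $\lambda$, so it would cross its own translate.

Write its endpoints as $-s_j<0<t_j$, and call $t_j/s_j$ its *slope* at $\ell$. Slope is invariant under orientation-preserving isometries of the pair of lines. It tends to $0$ or to $\infty$, according to which endpoint of $\ell$ belongs to $\xi$. The same holds at $\ell'$.

Consider the connector for which these limits would be $0$ at $\ell$ and $\infty$ at $\ell'$. If it lies in $\overline{\mathcal L}$, then, since $\ell'\in\pi\ell$, two translates of $\xi_j$ cross $\ell$ with slopes tending to $0$ and $\infty$. Translate each along $\ell$ so that $st\in[1,\lambda^2]$. The first then has $s\to\infty$ and $t\to0$. The second has $s\to0$ and $t\to\infty$. They eventually cross, contradicting $\xi_j\in\mathcal L$.

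Given $a$, choose $b$ so that $a\cup b$ fills $\Sigma$. The preimage of $a\cup b$ is connected, so any two lifts of $a$ are joined by a $\sim$-chain. Thus $h$ maps $\pi$-orbits in $\mathcal L$ onto $\pi'$-orbits in $\mathcal L'$.

*Recovering $\pi$.* The map $h$ preserves crossing, so it induces an isomorphism of curve graphs. This isomorphism preserves nonseparating curves, since a curve is separating exactly when its link is a nontrivial join.

Let $G$ be the group of orientation-preserving circle homeomorphisms that preserve every $\pi$-orbit in $\mathcal L$. Define $G'$ similarly, so that $hGh^{-1}=G'$. We claim that if $\ell$ covers a nonseparating curve $a$, then the subgroup of $G$ fixing both endpoints of $\ell$ is $\mathrm{Stab}_\pi(\ell)$. These stabilizers generate $\pi$, so the claim and its analogue for $\pi'$ finish the proof.

Let $u\in G$ fix the endpoints of $\ell$. Choose $b$ meeting $a$ once. The lifts of $b$ crossing $\ell$ form one $\mathrm{Stab}_\pi(\ell)$-orbit. After multiplying $u$ by an element of that stabilizer, we may assume that $u$ also fixes the endpoints of one such lift.

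Suppose $u$ fixes the endpoints of two crossing lines $\ell_1,\ell_2\in\mathcal L$. On each open boundary arc cut off by $\ell_1$, the map $u$ is increasing and has a fixed point. For any curve, the endpoints of its lifts crossing $\ell_1$ form a closed, discrete, $u$-invariant subset of that arc. So $u$ fixes these endpoints. The crossing graph of $\mathcal L$ is connected, as one sees from the lifts of a filling pair. Hence $u$ fixes all endpoints of $\mathcal L$. These are dense, so $u$ is the identity. ∎

## 7. Proofs of the main results

### Proof of Theorem A

Let $F:P\to P'=P_{g',n'}$ be a $K$-quasi-isometry, with quasi-inverse $\bar F$. We write $\mathcal D',\pi',p',\mathcal L',H'_c,J'$ for the objects associated with $P'$. Cohomological dimension is a quasi-isometry invariant of groups with finite classifying spaces [G2], so $n=n'$.

**Step 1. The induced bijection of full discs.**

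Fix $c\in\mathcal D$ and identify $H_c$ with $\pi\times B$ by Lemma 2.1. For each $b\in B$, the set $\pi\times b\mathbb Z^k$ is a uniformly quasi-isometrically embedded copy of $M$. By Proposition 5.2, its image under $F$ lies uniformly close to some $H'_{c(b)}$, and $p'F(\cdot,b):\pi\to\pi'$ is a uniform quasi-isometry.

For any $b,b'$, the maps $F(\cdot,b)$ and $F(\cdot,b')$ are at finite distance. So $F(\pi\times\{b\})$ lies in finite neighbourhoods of both $H'_{c(b)}$ and $H'_{c(b')}$. Its projection to $\pi'$ is coarsely dense. By (F7) and Lemma 3.2, this forces $c(b)=c(b')$. Call this curve $F_*c$.

The uniform quasi-isometries $p'F(\cdot,b)$ all have the same boundary homeomorphism $h_c$, so they are uniformly close to one another. Choose one and call it $F_c$. We have shown:

$(**)$ *The set $F(H_c)$ lies in a uniform neighbourhood of $H'_{F_*c}$, and $p'F$ is uniformly close to $F_c\,p$ on $H_c$.*

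By (F7) and Lemma 3.2, no $H_c$ lies in a finite neighbourhood of another. Hence $F_*:\mathcal D\to\mathcal D'$ depends only on $F$ up to finite distance, and it is a bijection with inverse $\bar F_*$. The boundary map of $\bar F$ at $F_*c$ is $h_c^{-1}$.

**Step 2. The genus.**

Let $c\ne c'$ lie in a full annulus $A$. By (F7), $F(J(c,c'))$ is at finite Hausdorff distance from $J'(F_*c,F_*c')$. On $J(c,c')$, both $F_c\,p$ and $F_{c'}p$ are at finite distance from $p'F$. Applying Lemma 3.2 in both surfaces, we find a full annulus $A'$ containing $F_*c$ and $F_*c'$ such that
$$h_c(\ell_A)=\ell_{A'},\qquad h_c=h_{c'}\text{ on both endpoints of }\ell_A.\tag{7.1}$$

By Lemma 3.1, $h_c(\mathcal L)\subset\mathcal L'$. Using $\bar F$ gives equality. By Proposition 6.1, $h_c$ is the boundary map of an isomorphism $\phi_c:\pi\to\pi'$. Thus $g=g'$, which proves (1). From now on $P'=P$.

**Step 3. The outer class of $\phi_c$ does not depend on $c$.**

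The isomorphism $\phi_c$ is at finite distance from the uniform quasi-isometry $F_c$. So it changes translation lengths by a uniformly bounded factor. Hence the classes $[\phi_c]$ lie in a finite subset of $\mathrm{Out}(\pi)=\mathrm{Mod}^\pm(\Sigma)$ depending only on $K$.

Let $E$ be the finite set of nontrivial elements of the form $[\phi_c]^{-1}[\phi_{c'}]$. Suppose $c,c'\subset A$. A primitive element of $\pi$ is determined by its attracting fixed point, so (7.1) shows that $\phi_c$ and $\phi_{c'}$ agree on $\pi_1(A,*_1)$. Thus $[\phi_c]^{-1}[\phi_{c'}]$ fixes the oriented core of $A$. By Lemma 3.3(2), $[\phi_c]$ is constant.

Lift this class to $\varphi_0\in\mathrm{Mod}^\pm(S)$ fixing each marked point. In Step 4 we replace $F$ by $x\mapsto\varphi_0^{-1}F(x)\varphi_0$. Each $h_c$ is then the boundary action of an element $\gamma_c\in\pi$.

**Step 4. The bijection $F_*$ is induced by a mapping class.**

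Choose $x_c\in P$ with
$$x_cc=F_*c,\qquad p(x_c)=\gamma_c.$$
By Lemma 2.1, such an element exists and is unique up to right multiplication by a braid supported in $D_c$. For a nonseparating curve $a$ of $S$, choose $c\in\mathcal D$ disjoint from $a$ and set
$$\theta(a)=x_ca.$$

We check that this does not depend on $c$. By Lemma 3.3(1), it suffices to compare distinct $c,c'\subset A$ with $A\subset\Sigma-a$. Take $A'$ as in (7.1). The annuli $x_cA$ and $A'$ both contain $F_*c$ and have the same axis, so they are equal by Lemma 3.1. Likewise $x_{c'}A=A'$. Thus $y=x_c^{-1}x_{c'}$ preserves $A$.

Since $y$ is isotopic to the identity in $\Sigma$, it preserves each boundary curve of $A$. Nonperipheral curves of $\Sigma-A$ that are isotopic in $\Sigma$ are isotopic in $\Sigma-A$, as one sees by cutting along the geodesic core. So $y$ fixes every essential curve in $\Sigma-A$. In particular, $x_ca=x_{c'}a$.

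The same construction for $\bar F$ uses the elements $x_c^{-1}$ and gives an inverse to $\theta$. Two curves meeting exactly once have connected complement, so some $c\in\mathcal D$ is disjoint from both. Hence $\theta$ and its inverse preserve intersection number one. By (F5), $\theta$ is induced by some $\varphi_1\in\mathrm{Mod}^\pm(S)$.

For each $c$, the element $x_c^{-1}\varphi_1$ fixes all nonseparating curves disjoint from $c$. These fill $\Sigma-D_c$, so it fixes $c$. Therefore $\varphi_1c=F_*c$. Moreover, the image of $\varphi_1$ in $\mathrm{Mod}^\pm(\Sigma)$ fixes every nonseparating curve, so it lies in a fixed finite group.

Return to the original $F$. The bijection $F_*$ is induced by $\varphi=\varphi_0\varphi_1$, and the image of $\varphi$ in $\mathrm{Mod}^\pm(\Sigma)$ lies in a finite set depending only on $K$. So $\varphi\in P\eta$ for some $\eta$ in a finite set $\Omega$ depending only on $K$.

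**Step 5. Bounded distance and uniqueness.**

Conjugation by $\varphi$ sends $\mathrm{Stab}_P(c)$ to $\mathrm{Stab}_P(\varphi c)$, so it induces $c\mapsto\varphi c$ on $\mathcal D$. The map $x\mapsto\varphi x\eta^{-1}$ is at finite distance from this conjugation. It is a uniform quasi-isometry, being a left translation composed with one of finitely many automorphisms. Thus
$$F_0(x)=\varphi^{-1}F(x)\eta$$
is a uniform quasi-isometry inducing the identity on $\mathcal D$.

Fix $c_1\in\mathcal D$ such that $c_0\cup c_1$ fills $S$. Then $J(c_0,c_1)$ is finite. Every $x\in P$ lies within a fixed distance of $H_{xc_i}=xH_{c_i}$ for $i=0,1$. By $(**)$, the element $x^{-1}F_0(x)$ lies in uniform neighbourhoods of both $H_{c_0}$ and $H_{c_1}$. By (F7), it lies in a finite set depending only on $K$. This proves (3) and the existence statement in (2).

For uniqueness, $\mathcal D$ is invariant under $\mathrm{Mod}(S)$, so it is dense in $\mathcal{PML}(S)$ by minimality. A mapping class acting trivially on $\mathcal D$ therefore fixes every curve. It is trivial because $g,n\ge2$. ∎

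### Proof of Corollary B

The stated condition is clearly sufficient. Conversely, let $q:\Gamma\to P$ be a quasi-isometry. Conjugating left translations by $q$ gives uniform quasi-isometries $F_\gamma$ of $P$, for $\gamma\in\Gamma$. Theorem A(2) turns these into a homomorphism $\Theta:\Gamma\to\mathrm{Mod}^\pm(S)$.

By Theorem A(3), the image lies in finitely many cosets of $P$, so $\Gamma_0=\Theta^{-1}(P)$ has finite index in $\Gamma$. The same statement shows that, for $\gamma\in\Gamma_0$, the map $F_\gamma$ is uniformly close to left translation by $\Theta(\gamma)$. Evaluating at $q(1)$ shows that $\Theta|_{\Gamma_0}$ is at finite distance from $q|_{\Gamma_0}$. So $\Theta|_{\Gamma_0}:\Gamma_0\to P$ is a quasi-isometry, and it has finite kernel and finite index image. ∎

### The commensurator theorem

An isomorphism $f:\Gamma_1\to\Gamma_2$ between finite index subgroups of $P$ defines an element $\varphi$ of $\mathrm{QI}(P)=\mathrm{Mod}^\pm(S)$. Left translation by $x\in P$ corresponds to $x$ itself. The map $f$ conjugates left translation by $x$ to left translation by $f(x)$. Hence $f(x)=\varphi x\varphi^{-1}$ for all $x\in\Gamma_1$, which is [KY1, Theorem 1.1(i)].
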